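\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,esint}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\ncRCD}{\mathsf{ncRCD}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
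\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[RCD spaces with boundary]{Three-dimensional RCD spaces with boundary and the doubling conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double of a non-collapsed $\RCD(K,N)$ space along its boundary is again an $\RCD(K,N)$ space, in every dimension. We deduce that non-collapsed $\RCD(K,3)$ spaces are topological orbifolds with boundary, and we classify those with nonempty boundary and positive or nonnegative Ricci curvature. This completes the topological classification of non-collapsed $\RCD(0,3)$ spaces.
\end{abstract}

\maketitle

\section{Introduction}

A sign condition on the Ricci curvature leaves few possibilities for the topology of a three-dimensional space. For closed manifolds this goes back to Hamilton \cite{Ham}. Building on \cite{GGG}, Deng, Galaz-Garc\'ia, Guijarro and Munn \cite{DGGM} treated closed three-dimensional Alexandrov spaces whose Hausdorff measure satisfies $\CD^*(2,3)$ or $\CD^*(0,3)$. These are examples of non-collapsed $\RCD$ spaces, a class whose topology was then out of reach.

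The Alexandrov hypothesis has since been removed for spaces without boundary. Bru\`e, Pigati and Semola \cite{BPS} and Deng and Pigati \cite{DP} showed that such a space is a topological orbifold. Cucinotta, Magnabosco and Semola \cite{CMS} then classified the non-collapsed $\RCD(0,3)$ spaces without boundary, compact or not, and recorded the case of nonempty boundary as an open problem. We solve that problem here. (For collapsed spaces, which we do not consider, see \cite{BD}.) We use the following terminology from \cite{DPG}.

\begin{definition}
Let $N\geq2$ be an integer. A metric space $X$ is an \emph{$\ncRCD(K,N)$ space} if $(X,d,\Haus^N)$ is an $\RCD(K,N)$ space with full support. A \emph{regular boundary point} is a point at which some tangent cone is the half-space $(\R^N_+,0)$. The \emph{boundary} $\partial X$ is the closure of the set of these points. The \emph{double} $\wh X$ is the length space obtained by gluing two copies of $X$ along $\partial X$.
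\end{definition}

We begin with positive curvature. Let $D^k$ be the closed unit ball of $\R^k$, so that $D^3/\{\pm1\}$ is the closed cone over $\RP^2$.

\begin{theorem}\label{THM:POS}
Let $X$ be an $\ncRCD(2,3)$ space with $\partial X\neq\emptyset$. Then $X$ is homeomorphic to $D^3$ or to $D^3/\{\pm1\}$.
\end{theorem}

Theorem \ref{THM:POS} is proved in Section \ref{SEC:POS}. For nonnegative curvature no compactness is assumed, and in all but three topological types the metric itself is rigid.

\begin{theorem}\label{THM:NONNEG}
Let $X$ be an $\ncRCD(0,3)$ space with $\partial X\neq\emptyset$. Then one of the following holds.
\begin{enumerate}
\item $X$ is homeomorphic to $D^3$, $D^3/\{\pm1\}$ or $\R^3_+$.
\item $X$ is isometric to $S\times[0,\infty)$, to $S\times[-a,a]$, or to the quotient of $S\times[-a,a]$ by $(x,t)\mapsto(\alpha x,-t)$. Here $S$ is a nonnegatively curved Alexandrov surface without boundary, and $\alpha$ is an isometric involution of $S$ with discrete, possibly empty, fixed set.
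\item $X$ is isometric to a quotient of $D\times\R$ by $1$, $\Z_2$, $\Z$ or $\Z_2*\Z_2$, where $D$ is a nonnegatively curved Alexandrov disc or half-plane. In this case $X$ is homeomorphic to
\begin{itemize}
\item a solid torus, a solid Klein bottle or $(D^2\times\s^1)/\big((x,\zeta)\sim(-x,\bar\zeta)\big)$, or
\item $D^2\times\R$, $(D^2\times\R)/\{\pm1\}$ or $S\times[0,\infty)$, with $S$ a plane, an open cylinder or an open M\"obius band.
\end{itemize}
\end{enumerate}
\end{theorem}

The proof is given in Section \ref{SEC:NONNEG}. Every space on the list carries an Alexandrov metric of nonnegative curvature. Together with \cite{CMS}, the theorem therefore shows that every $\ncRCD(0,3)$ space is homeomorphic to a nonnegatively curved Alexandrov space. For compact smooth manifolds with mean convex boundary, compare \cite{MSY}.

In Alexandrov geometry, questions about the boundary are reduced to the case without boundary by Perelman's doubling theorem \cite{Per}. The analogous statement for $\ncRCD$ spaces is known as the doubling conjecture. It is a special case of a gluing conjecture of Kapovitch, Ketterer and Sturm \cite[Conjecture 1.6]{KKS}. It was known for smooth convex domains \cite{PS}, for Alexandrov spaces \cite{KKS}, and for non-collapsed limits of manifolds with convex boundary. We refer to Pasqualetto, Peng and Violo \cite{PPV} for its history and for equivalences among several of its consequences. Most of this paper is devoted to its proof.

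\begin{theorem}\label{THM:DOUBLE}
Let $K\in\R$ and $N\geq 2$. If $X$ is an $\ncRCD(K,N)$ space with $\partial X\neq\emptyset$, then $\wh X$ is an $\ncRCD(K,N)$ space without boundary.
\end{theorem}

The theorem implies the stability of boundary points conjectured by Bru\`e, Naber and Semola \cite{BNS} (Corollary \ref{COR:STAB}). As explained in \cite{PPV}, it also gives the Laplacian comparison for the distance to the boundary asked for in \cite[Open Question 7.3]{BNS}. We do not address the gluing of two different spaces. In dimension three we obtain the remaining case of Mondino's orbifold conjecture, as stated in \cite{BPS}.

\begin{theorem}\label{THM:ORB}
Let $X$ be an $\ncRCD(K,3)$ space. Every point of $\partial X$ has a neighborhood homeomorphic to $\R^3_+$, with $\partial X$ corresponding to the boundary plane. Every other point has a neighborhood homeomorphic to $\R^3$ or to $\R^3/\{\pm1\}$.
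\end{theorem}

Let us describe the proof of Theorem \ref{THM:DOUBLE}. As in \cite{PS}, the Laplacian of the double splits into a Neumann and a Dirichlet part. The difficulty is Bochner's inequality, up to the boundary, for a harmonic function $u$ that vanishes there. On a smooth manifold the boundary term for $u$ is the mean curvature. It is the trace of the boundary terms for Neumann functions, whose sign is known. In an $\RCD$ space one cannot simply take this trace, because gradients of Neumann functions may degenerate on a set whose capacity we do not control. We take the trace approximately, at every location and scale, by linearizing in harmonic coordinates. The contracted Bianchi identity then shows that the errors are summable over the scales. The compactness needed for this scheme comes from a continuity argument in the volume density.

Harmonic coordinates for Ricci curvature go back to \cite{DK}. Lemma \ref{LEM:CHART} adapts the transformation theorem of \cite{CJN} and the stopping-time argument of \cite{JN}. The reduction to cones by induction on the dimension is modeled on \cite{Per}, and the use of branched double covers in Sections \ref{SEC:POS} and \ref{SEC:NONNEG} follows \cite{GGG,DGGM}.

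\section{Background and Preliminaries}

\subsection{Non-collapsed spaces and their boundary}
Let $X$ be an $\ncRCD(K,N)$ space. We write $\vol=\Haus^N$, $X^\circ=X\setminus\partial X$ and $\sigma=\Haus^{N-1}|_{\partial X}$. The \emph{density} $\vartheta(x)=\lim_{r\to0}\vol B_r(x)/(\omega_Nr^N)$ is lower semicontinuous and takes values in $(0,1]$. It is at most $1/2$ on $\partial X$. When $K=0$, the limit of the same ratio as $r\to\infty$ is the \emph{asymptotic volume ratio}.

We use freely the Bishop--Gromov inequality, and the compactness, volume convergence and volume rigidity theorems of \cite{DPG}. If $K=0$ and $\vartheta(x)$ equals the asymptotic volume ratio, then $X$ is a cone with tip $x$. For $N\geq3$, a cone is $\ncRCD(0,N)$ if and only if its cross-section is $\ncRCD(N-2,N-1)$; see \cite{DPG,Ket}.

\begin{theorem}[{\cite[Theorems 1.2, 1.4, 1.8]{BNS}}]\label{THM:BNS}
Let $X$ be an $\ncRCD(-1,N)$ space.
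\begin{enumerate}
\item If $\vol B_1(x)\geq v$ and $r\leq1$, then $\sigma(B_r(x))\leq Cr^{N-1}$ and $\vol(B_r(\partial X)\cap B_1(x))\leq Cr$, with $C=C(N,v)$.
\item $\sigma$-almost every point is a regular boundary point, and the tangent cone at a regular boundary point is unique.
\item A small ball that is sufficiently close, relative to its radius, to a ball centered on the boundary of $\R^N_+$ meets $\partial X$.
\item The measures $\sigma$ converge weakly along non-collapsed convergent sequences.
\end{enumerate}
\end{theorem}

By (2) and (4), $\sigma(B_r(z))/r^{N-1}\to\omega_{N-1}$ at every regular boundary point $z$. In particular $\supp\sigma=\partial X$.

Suppose that $K=0$, $\partial X=\emptyset$ and $\vol B_1(x)\geq v$. By (3) and Bishop--Gromov, a point $y$ with $\vol B_t(y)\leq(1-\kappa)\omega_Nt^N$ lies in the quantitative stratum $\mathcal S^{N-2}_{\eta,t}$ for some $\eta=\eta(N,v,\kappa)$. Thus \cite[Theorem 2.4]{ABS} gives, for $t\leq1$,
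\begin{equation}\label{EQ:ABS}
\vol B_t\big(\{y\in B_5(x):\vol B_t(y)\leq(1-\kappa)\omega_Nt^N\}\big)\leq C(N,v,\kappa)\,t^{3/2}.
\end{equation}

\subsection{Calculus}
Let $\cT(X)$ be the algebra of compactly supported Lipschitz functions with bounded Laplacian. The Laplacian of $X$ is the one defined by its Cheeger energy, so it carries the Neumann condition on $\partial X$. We need the following facts about $\ncRCD(K,N)$ spaces.

\begin{enumerate}
\item[(C1)] For a closed set $A$ and $t\leq1$ there is $\eta\colon X\to[0,1]$, equal to $1$ on $A$ and supported in $B_t(A)$, with $t|\nabla\eta|+t^2|\Delta\eta|\leq C(K,N)$ \cite{MN}.
\item[(C2)] If $\Delta f\in W^{1,2}_{loc}\cap L^\infty_{loc}$ on an open set, then $f$ is locally Lipschitz there and $|\nabla f|^2\in W^{1,2}_{loc}$. For nonnegative $\varphi\in\cT(X)$ supported in that set,
\begin{equation}\label{EQ:BE}
\frac12\int|\nabla f|^2\Delta\varphi\geq\int\varphi\Big(\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2+\frac{(\Delta f)^2}{N}\Big).
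\end{equation}
The same holds with $|\Hess f|^2$ in place of $(\Delta f)^2/N$. See \cite{Jiang,EKS,Gigli}.
\item[(C3)] Along a convergent sequence of spaces, uniformly bounded functions with uniformly bounded Laplacians subconverge locally uniformly and strongly in $W^{1,2}_{loc}$, and their Laplacians converge weakly. A harmonic function on a ball of the limit is, on any smaller ball, such a limit of harmonic functions \cite{AH}.
\item[(C4)] There is $\ell=\ell(N)\geq100$ with the following property. If $K=0$ and $u_1,\dots,u_k$ are harmonic on $B_{\ell r}(x)$ with orthonormal gradients, then $B_{10r}(x)$ is isomorphic to a ball in a product $Y\times\R^k$, with $(u_1,\dots,u_k)$ as the projection to $\R^k$ \cite[Section 3]{BNS}.
\item[(C5)] An injective, locally Lipschitz map $F$ from an open subset of $X$ to $\R^N$ pushes $\det(\langle\nabla F^a,\nabla F^b\rangle)^{1/2}\vol$ forward to Lebesgue measure on its image. This is the area formula of \cite{Kir}, with the differential identified as in \cite{GP}.
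\end{enumerate}

Conversely, consider an infinitesimally Hilbertian space with at most exponential volume growth and the Sobolev-to-Lipschitz property. It is $\RCD(K,N)$ if \eqref{EQ:BE} holds whenever $f\in D(\Delta)$, $\Delta f\in W^{1,2}$, $0\leq\varphi\in D(\Delta)\cap L^\infty$ and $\Delta\varphi\in L^\infty$; see \cite{EKS,CM,Li}.

\subsection{The double}\label{SUBSEC:DOUBLE}
We call the two copies of $X$ in $\wh X$ its \emph{sheets}. A function $f$ on $\wh X$ has an even part $f_e$ and an odd part $f_o$ under the reflection, and we view both as functions on $X$.

The Lipschitz functions on $\wh X$ are the pairs of Lipschitz functions on $X$ that agree on the null set $\partial X$. Passing to the closure, $f\in W^{1,2}(\wh X)$ if and only if $f_e\in W^{1,2}(X)$ and $f_o\in W^{1,2}_0(X^\circ)$, and $|\nabla f|$ is computed on each sheet. So $\wh X$ is infinitesimally Hilbertian, and its Laplacian is the sum of the Laplacian of $X$ and the Dirichlet Laplacian of $X^\circ$. We call $u$ \emph{Dirichlet harmonic} on an open subset of $X$ if its odd extension is harmonic.

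A continuous function in $W_0^{1,2}(X^\circ)$ vanishes quasi-everywhere on $\partial X$, hence $\sigma$-almost everywhere, hence everywhere on $\partial X$. It follows that $\wh X$ inherits the Sobolev-to-Lipschitz property from $X$.

We say that $X$ \emph{doubles} if $\partial X=\emptyset$ or $\wh X$ is $\ncRCD(K,N)$.

\begin{lemma}\label{LEM:APRIORI}
If $X$ doubles and $z\in\partial X$, then $\partial\wh X=\emptyset$ and $\sigma(B_r(z))\geq c\vol(B_r(z))/r$. Here $c>0$ depends only on $N$ and a lower bound for $Kr^2$.
\end{lemma}

\begin{proof}
Clearly $\partial\wh X\subset\partial X$, and $\wh X$ has density $1$ at $\sigma$-almost every point. So $\Haus^{N-1}(\partial\wh X)=0$, which forces $\partial \wh X=\emptyset$. Each sheet occupies half of the ball of radius $r$ about $z$, and its perimeter measure is at most $C(N)\sigma$. The relative isoperimetric inequality in $\wh X$ gives the estimate (compare \cite{PPV}).
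\end{proof}

\subsection{Three-dimensional spaces without boundary}
Recall that $\ncRCD(K,2)$ spaces are Alexandrov surfaces of curvature at least $K$ \cite{LS}.

\begin{theorem}\label{THM:3D}
Let $Z$ be an $\ncRCD(K,3)$ space without boundary.
\begin{enumerate}
\item \cite{BPS,DP} A point is a manifold point if and only if the cross-sections of its tangent cones are spheres. The other points form a locally finite set and have neighborhoods homeomorphic to $\R^3/\{\pm1\}$.
\item \cite{BBP,DP} If the manifold part of $Z$ is not orientable, the completion of its orientation cover is an $\ncRCD(K,3)$ manifold. The deck involution is an isometry whose fixed points correspond to the non-manifold points of $Z$.
\item \cite[Theorem 1.10]{BPS} If $K\geq-2$, $B_2(x)$ is a manifold and $\vol B_1(x)\geq v$, then $B_r(x)$ is contractible in $B_{Cr}(x)$ for $r\leq r_0$, where $C$ and $r_0$ depend only on $v$.
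\item \cite[Theorem 1.9]{BPS}, \cite[Theorem 1.10]{CMS} Let $K=0$ and let $Z$ be a noncompact manifold. Then $Z$ is homeomorphic to $\R^3$ or its universal cover splits a line. If $Z$ has Euclidean volume growth, it is homeomorphic to $\R^3$.
\end{enumerate}
\end{theorem}

In \cite{BPS} the hypotheses of (3) are imposed on all of $Z$. The proof there, by Green balls around $x$, uses them only near $x$.

\section{Harmonic functions that vanish on the boundary}

In this section we fix $N\geq2$ and $\Theta\in(0,1]$, and we assume:
\begin{equation}\tag{$\mathrm H_\Theta$}
\text{every $\ncRCD(0,N)$ space with asymptotic volume ratio at least $\Theta$ doubles.}
\end{equation}
Given an $\ncRCD(-1,N)$ space $X$, we work on $M=X\times\R$, of dimension $n=N+1$. Note that $\partial M=\partial X\times\R$ and $\wh M=\wh X\times\R$. For a Dirichlet harmonic function $u$ on an open subset of $M$, set
\[
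w=|\nabla u|^2,\qquad T(\varphi)=\int_M w\,(\Delta\varphi+2\varphi).
\]
By (C2), $T(\varphi)\geq0$ if $\varphi\geq0$ is supported away from $\partial M$. Our aim is to drop this restriction.

\begin{proposition}\label{PRO:BOCHNER}
There is $\delta=\delta(N,\Theta)>0$ such that the following holds. Let $u$ be Dirichlet harmonic on an open set $\Omega\subset\{\vartheta>\Theta-\delta\}\times\R$. Then $T(\varphi)\geq0$ for every nonnegative $\varphi\in\cT(M)$ supported in $\Omega$.
\end{proposition}

\subsection{Blow-up sequences}
A pointed space $(X,x)$ is \emph{$\delta$-controlled} if it is $\ncRCD(-\delta,N)$ and $\vol B_t(y)\geq(\Theta-\delta)\omega_Nt^N$ for all $y\in B_{1/\delta}(x)$ and $t\leq1/\delta$. In that case $(r^{-1}X,y)$ is also $\delta$-controlled for $y\in B_{1/(2\delta)}(x)$ and $r\leq1/2$. If $\vartheta(x)>\Theta-\delta$, then $(r^{-1}X,y)$ is $\delta$-controlled for all $y$ near $x$ and all small $r$. Limits of $\delta_i$-controlled spaces with $\delta_i\to0$ double, by $(\mathrm H_\Theta)$.

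\begin{lemma}\label{LEM:DENSITY}
There are $\delta_0,c_0>0$ such that, if $(X,x)$ is $\delta_0$-controlled, then $\sigma(B_r(z))\geq c_0r^{N-1}$ for all $z\in\partial X\cap B_{1/(2\delta_0)}(x)$ and $r\leq1/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:APRIORI} there is $c_0\leq\omega_{N-1}/2$ such that $\sigma(B_r(z))\geq2c_0r^{N-1}$ at all boundary points of the spaces in $(\mathrm H_\Theta)$. Fix $R$ with $2(R-1)^{N-1}>R^{N-1}$. We claim that, for small $\delta_0$ and $\delta_0$-controlled $(X,z)$,
\[
\sigma(B_1(z))\geq c_0\quad\Longrightarrow\quad\sigma(B_R(z))\geq c_0R^{N-1}.
\]
Otherwise Theorem \ref{THM:BNS}(4) gives a limit space with a boundary point in $\overline B_1(z)$ and with $\sigma(B_R(z))\leq c_0R^{N-1}$. This contradicts the choice of $c_0$ and $R$.

If $z$ is a regular boundary point, the desired bound holds at the radius $R^{-j}r$ for large $j$, and the claim propagates it up to $r$. Regular boundary points are dense in $\partial X$.
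\end{proof}

A \emph{$\delta$-ball} is a pair $(z,r)$ with $z=(x,t)\in\partial M$ and $r\leq\delta$, such that $(r^{-1}X,x)$ is $\delta$-controlled. A \emph{blow-up sequence} is a sequence of $\delta_i$-balls $(z_i,r_i)$ in spaces $M_i$, with $\delta_i\to0$. Along such a sequence we rescale distances and harmonic functions by $1/r_i$, which leaves gradients unchanged and makes the curvature bound $-r_i^2$. We write $B_R$ and $\wh B_R$ for the balls about $z_i$ in the rescaled $M_i$ and $\wh M_i$. We pass to subsequences without comment and often omit $i$.

\begin{lemma}\label{LEM:COMPACT}
Along a blow-up sequence, $M_i\to M_\infty$, $\partial M_i\to\partial M_\infty$ and $\wh M_i\to\wh M_\infty$, and $\wh M_\infty$ is an $\ncRCD(0,n)$ space without boundary. Harmonic functions on balls of $\wh M_i$ that are bounded in $L^2$ converge, locally uniformly and strongly in $W^{1,2}_{loc}$, to a harmonic function. For odd functions a bound on the energy suffices.
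\end{lemma}

\begin{proof}
The boundaries converge by Lemma \ref{LEM:DENSITY} and Theorem \ref{THM:BNS}(4), and hence so do the doubles. The limit is described by $(\mathrm H_\Theta)$ and Lemma \ref{LEM:APRIORI}.

The convergence of functions is a local matter. By (C3), it remains to consider odd functions near the boundary. The two-sided bounds on $\sigma$ imply that $\partial M_i$ has uniformly positive capacity density. So Dirichlet harmonic functions satisfy a uniform Poincar\'e inequality without mean and a uniform H\"older estimate up to the boundary \cite{BMS}. Their limit has locally finite energy, vanishes on $\partial M_\infty$ and is harmonic elsewhere. It is therefore Dirichlet harmonic. The energies converge because $2\int\varphi|\nabla u|^2=\int u^2\Delta\varphi$ for $\varphi\in\cT(M_i)$.
\end{proof}

\subsection{Harmonic charts}
For a map $F$ to $\R^n$ we set
\[
H^{ab}=\langle\nabla F^a,\nabla F^b\rangle,\qquad h=H-I,\qquad J=(\det H)^{1/2},\qquad\Phi=|\log H|,
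\]
where $|\cdot|$ is the operator norm and $\Phi=\infty$ if $H$ is singular. Let $\ell=\ell(n)$ be as in (C4), let $L=\ell^3$, and let $Q\subset\R^n$ be the ball of radius $10\ell$ about the origin.

\begin{lemma}\label{LEM:CHART}
Along a blow-up sequence, let $F_i\colon\wh B_{1000\ell}\to\R^n$ be harmonic maps with $F_i(z_i)=0$ that converge to an isometry onto a Euclidean ball. For large $i$, the map $F_i$ is a homeomorphism from $\wh B_{20\ell}$ onto an open set containing $Q$, and it pushes $J\vol$ forward to Lebesgue measure. Moreover, for every $P>0$,
\begin{equation}\label{EQ:JN}
\int_{\wh B_{20\ell}}\Phi^3e^{P\Phi}=o\Big(\min\Big\{1,\int_{\wh B_{100\ell}}|h|^2\Big\}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We consider balls $B_t(x)\subset\wh M_i$ with $x\in\wh B_{200\ell}$ and $t\leq\ell$.

\emph{Step 1. Every sequence of such balls converges, after rescaling, to a Euclidean ball.} We may assume $t\to0$. If $x\in\partial M_i$, then by Bishop--Gromov the rescalings of $M_i$ converge to a space with asymptotic volume ratio at least $1/2$. Its double is $\ncRCD(0,n)$ by Lemma \ref{LEM:COMPACT}, so it is $\R^n$. This also covers the case $d(x,\partial M_i)=O(t)$. In the remaining case, the ball of radius $\min\{1,d(x,\partial M_i)/2\}$ about $x$ is almost Euclidean and lies in one sheet. Bishop--Gromov and volume rigidity then apply to the smaller balls.

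\emph{Step 2. Transformations.} Fix a small $\tau>0$. Call $B_t(x)$ \emph{good} if, for some invertible matrix $A$, the map $AF$ changes distances in $B_t(x)$ by at most $\tau t$. By Step 1 and Lemma \ref{LEM:COMPACT}, the rescalings of $A(F-F(x))$ along any sequence of good balls converge to a harmonic map $G$ of the Euclidean unit ball. This map is within $C\tau$ of an orthogonal map, so $|D^2G|\leq C\tau$ on the ball of radius $1/2$. Thus $DG(0)^{-1}G$ changes distances in the ball of radius $\kappa$ by at most $C\tau\kappa^2$. This is less than $\tau\kappa$ for a small $\kappa=\kappa(n)$.

Consequently, for large $i$, if $B_t(x)$ is good then so is $B_{\kappa t}(x)$, and $\fint_{B_{t/2}(x)}|AHA^t-I|\leq C\tau$. Balls with $t\geq\kappa$ are good for large $i$, so all balls are good. In particular $F$ is injective on $\wh B_{20\ell}$. By Step 1 and the Reifenberg theorem of \cite{CC}, this ball is a topological manifold. So $F$ is open, and its image contains $Q$. In our applications the last component of $F$ is odd, so $F(\partial M_i)$ lies in a hyperplane. In general $F(\partial M_i)$ is null because $F$ is H\"older with exponent $1-C\tau$ and $\partial M_i$ has dimension $n-1$. Applying (C5) on the open sheets gives the statement on measures.

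\emph{Step 3. Proof of \eqref{EQ:JN}.} By Step 2 there are $\tau=\tau_i\to0$ and, for each ball $D$ of radius at most $10$, a positive definite matrix $A_D$ with $\fint_D|H_D-I|\leq\tau$, where $H_D=A_D^{-1/2}HA_D^{-1/2}$. Put $\Phi_D=|\log H_D|$, and note that $\Phi\leq\Phi_D+|\log A_D|$.

Let $\eta\gg\tau$ be small. For almost every point of $D$ where $|H_D-I|>\eta$, take the largest concentric ball in $3D$ on which the average of $|H_D-I|$ is at least $\eta$. By Vitali's lemma these points are covered by balls $5D_j$, where the $D_j$ are disjoint and
\[
\fint_{D_j}|H_D-I|\geq\eta\geq\fint_{5D_j}|H_D-I|.
\]
Hence $\sum\vol D_j\leq C\tau\eta^{-1}\vol D$ and $\Phi_D\leq\Phi_{5D_j}+C\eta$. Take $\eta=\sqrt\tau$ and iterate. We get $\Phi_D\leq Ck\sqrt\tau$ outside a subset of $D$ of volume $(C\sqrt\tau)^k\vol D$. So $\fint_D\Phi_D^3e^{P\Phi_D}\to0$, uniformly in $D$. Since $A_D\to I$ for unit balls, the left side of \eqref{EQ:JN} tends to $0$.

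Now apply the same covering once to $h$, with $\eta$ fixed. Then $\sum\vol D_j\leq\eta^{-2}\int|h|^2$, and the average of $\Phi^3e^{P\Phi}$ over $5D_j$ is at most $C\eta^3+o(1)$. Outside these balls, $\Phi^3e^{P\Phi}\leq C\eta|h|^2$. So the left side of \eqref{EQ:JN} is at most $(C\eta+o(1))\int_{\wh B_{100\ell}}|h|^2$, and $\eta$ is arbitrary.
\end{proof}

\subsection{The excess}
From now on the indices $j,l$ range over $1,\dots,n-1$, and $y=(y',y_n)\in\R^n$. For a symmetric matrix $h$, let $h^\top=(h^{jl})$ be its tangential block, and let $h^+=h^\top\oplus h^{nn}$ be its block-diagonal part. Fix exponents
\[
s=\frac{2n+7}{n+4}\in\Big(\frac32,2\Big),\qquad 1<p<\frac2s.
\]

\begin{definition}
Let $u$ be Dirichlet harmonic on $B_{Lr}(z)$, where $z\in\partial M$. A \emph{frame} at $(z,r)$ is a map $F=(f_1,\dots,f_{n-1},u/\lambda)$, where $\lambda\neq0$ and the $f_j$ are harmonic on $B_{Lr}(z)\subset M$. We extend the $f_j$ evenly and $u$ oddly. Set
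\[
\cE(F)=\inf_k\fint_{B_{Lr}(z)}|h^+-k\circ F|\,J+\Big(\fint_{B_{Lr}(z)}|h|^2\Big)^{s/2}+r^{3/2},
\]
where $k$ ranges over block-diagonal symmetric matrices of harmonic polynomials that are even in $y_n$. The \emph{energy} and the \emph{excess} of $u$ at $(z,r)$ are
\[
\Lambda(z,r)=\fint_{B_{Lr}(z)}w,\qquad\Exc(z,r)=\min\Big\{\Lambda(z,r),\ \inf_F\lambda^2\cE(F)\Big\}.
\]
\end{definition}

Every frame satisfies $\Lambda\leq\lambda^2(1+\cE^{1/s})$, and $s>1$. Hence $\Exc>0$ when $\Lambda>0$. Moreover, if $\Exc/\Lambda\to0$ along a sequence, then frames with $\lambda^2\cE\leq2\Exc$ satisfy $\cE\to0$.

A function $\psi\in\cT(M)$ is \emph{admissible} at $(z,r)$ if it is nonnegative, is supported in $B_{2\ell r}(z)$, and satisfies
\[
\psi+r|\nabla\psi|+r^2|\Delta\psi|\leq C_0,\qquad\psi\geq1/C_0\ \text{ on }B_{\ell r}(z).
\]
Here $C_0=C_0(n)$ is large enough for the partition of unity in Section \ref{SUBSEC:SUM}. An \emph{$\eps$-family} at $(z,r)$ is an $\eps r$-separated subset of $\partial M\cap\overline B_r(z)$.

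The next lemma is the core of the proof. The measures $\nu'$ and $\nu''$ play the roles of the tangential trace and the normal component of the linearized Ricci tensor of the double.

\begin{lemma}\label{LEM:LINEAR}
Along a blow-up sequence, let $F_i$ be frames with $\lambda_i=1$ and $\cE_i=\cE(F_i)\to0$. Then $\wh B_{1000\ell}$ converges to a Euclidean ball, and there are nonnegative measures $\nu',\nu''$ on $B_{3\ell}(0)$, of mass at most $C$, with the following properties.
\begin{enumerate}
\item If $\psi_i$ are admissible and $\psi_i\to\psi$, then $r_i^{2-n}T(\psi_i)/\cE_i\to\frac12\int\psi\,d\nu''$.
\item If $\nu''(B_\ell(0))=0$, then $\nu'(B_3(0)\cap\{|y_n|\leq t\})\leq Ct$ for $t\leq1$.
\item For fixed $\eps\leq1/(2L)$ and any $\eps$-families $\cZ_i$,
\[
\limsup_i\frac1{\cE_i}\sum_{z'\in\cZ_i}\eps^{n-2}\Exc(z',\eps r_i)\leq C(\nu'+\nu'')\big(B_3(0)\cap\{|y_n|\leq2L\eps\}\big)+C\eps^{1/2}.
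\]
\end{enumerate}
The constant $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Normalize $F(z)=0$. By Lemma \ref{LEM:COMPACT} the frames converge to a harmonic map with $H=I$. By (C4), Lemma \ref{LEM:CHART} applies. We use $F$ to identify functions on $\wh M$ with functions on $Q$. Then $\vol=\rho\,dy$ with $\rho=1/J$, and the reflection becomes $y_n\mapsto-y_n$. Thus $h^+$ is even and $h^{jn}$ is odd. Norms below refer to $dy$ and to arbitrary compact subsets of $Q$. Derivatives of functions on $Q$ are Euclidean and distributional.

Put $q=\cE^{1/s}$. The letter $E$ denotes any tensor with $|E|\leq C\Phi^2e^{C\Phi}$. The symbol $\partial$ without an index denotes any homogeneous first-order operator with constant coefficients. Since $\int|h|^2\,d\vol\leq Cq^2$, estimate \eqref{EQ:JN} gives
\begin{equation}\label{EQ:ERR}
\|h\|_2\leq Cq,\qquad\|E\|_2=o(q),\qquad\|E\|_p\leq Cq^{2/p}=o(\cE).
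\end{equation}
Also $q^2+r^2=o(\cE)$, and $\rho\to1$ in every $L^P$. Choose $k$ almost optimal in the definition of $\cE$, and write
\[
h^+=k+\cE v_i.
\]
Then $\|v_i\|_1\leq C$. Hence $\|k\|_1\leq Cq$, and so $\|k\|_{C^2}\leq Cq$.

\emph{Step 1. The equations.} Let $m=h-\frac12(\tr h)I$, so that $\rho H=I+m+E$. Harmonicity of $F$ reads $\partial_b(\rho H^{ab})=0$, that is,
\begin{equation}\label{EQ:GAUGE}
\partial_bm^{ab}=\partial E.
\end{equation}
Therefore $\partial_n^2m^{nn}-\partial_j\partial_lm^{jl}=\partial\partial E$. With $\Delta'=\sum_j\partial_j^2$, this says
\begin{equation}\label{EQ:TRACE}
\partial_n^2(h^{nn}-\tr h^\top)=2\partial_j\partial_lh^{jl}-\Delta'\tr h+\partial\partial E.
\end{equation}
In particular
\begin{equation}\label{EQ:W}
\Delta h^{nn}=\partial\partial h^\top+\partial\partial E.
\end{equation}

For $\zeta\in C_c^\infty(Q)$, the Laplacian of $\zeta\circ F$ on $\wh M$ is $H^{ab}\partial_a\partial_b\zeta$. Consider the matrix-valued distribution
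\[
\mu=\partial_a\partial_b(\rho H^{ab}h)+2r^2\rho H=\Delta h+\partial\partial E+2r^2\rho H.
\]
Apply (C2) on each sheet to linear combinations of the $f_j$. Since $|\nabla f_j|^2\in W^{1,2}_{loc}(M)$, we may test with $\zeta\circ F\in W^{1,2}(M)$ for any $\zeta\geq0$. Apply (C2) also to linear combinations of all components of $F$, in the open sheets. We obtain
\begin{equation}\label{EQ:POSITIVE}
\mu^\top\geq0\ \text{ and }\ \tr\mu^\top\geq2\rho\sum_j|\Hess f_j|^2\ \text{ on }Q,\qquad\mu\geq0\ \text{ on }Q\setminus\{y_n=0\}.
\end{equation}
As $\Delta k=0$, testing with a cutoff function shows that $\mu^\top$ has locally mass at most $C\cE$.

\emph{Step 2. The limit.} The distribution $\Delta v_i^\top$ is the sum of a bounded measure and of second derivatives of functions that tend to $0$ in $L^p$. Since $p<n/(n-1)$, the Calder\'on--Zygmund inequality and the compactness of Newtonian potentials show that $v_i^\top$ converges in $L^p_{loc}$. By \eqref{EQ:W},
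\[
\Delta v_i^{nn}=\partial\partial v_i^\top+\partial\partial E/\cE+\partial\partial k^\top/\cE.
\]
The last term is harmonic, and the equation shows that it is bounded as a distribution. So it is locally bounded in $C^\infty$. Hence $v_i^{nn}$ converges in $L^p_{loc}$ as well.

Let $v=\lim v_i$ and $\nu^+=\Delta v$. Put $\nu'=\tr\nu^\top$ and $\nu''=\nu^{nn}$. By \eqref{EQ:POSITIVE}, $\nu^\top\geq0$ on $Q$. Off the hyperplane $\{y_n=0\}$, the nonnegative matrices $\mu/\cE$ have bounded diagonal. So they converge there to a nonnegative matrix measure $\nu$ with block-diagonal part $\nu^+$.

Apply $\Delta$ to \eqref{EQ:TRACE}, divide by $\cE$ and pass to the limit:
\[
\partial_n^2(\nu''-\nu')=\Delta\big(2\partial_j\partial_lv^{jl}-\Delta'\tr v\big).
\]
Integrate this against a function $\phi(y')\in C_c^\infty$, on a cylinder in $Q$. The right side becomes $g_1''+g_2$ with $g_1,g_2\in L^p_{loc}(dy_n)$. Therefore
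\begin{equation}\label{EQ:NOATOM}
\text{the distribution $\langle\nu''-\nu',\phi\rangle$ in the variable $y_n$ is a locally integrable function.}
\end{equation}
Let $\phi\geq0$. Then $\langle\nu'',\phi\rangle$ is a measure, it is nonnegative away from $y_n=0$, and its atom at $0$ equals that of $\langle\nu',\phi\rangle\geq0$. So $\nu''$ is nonnegative on products $\phi(y')\chi(y_n)$ of nonnegative functions. Mollifying with such products, we get $\nu''\geq0$. The mass bounds follow from $\|v\|_1\leq C$.

\emph{Step 3. Proof of (1) and (2).} Extend $\psi_i$ evenly. In the rescaled double, $\int\Delta\psi_i=0$ and the Laplacian of $k\circ F$ is $h^{ab}\partial_a\partial_bk$. Hence
\[
2r^{2-n}T(\psi_i)=\int\psi_i\,h^{ab}\partial_a\partial_bk^{nn}\,d\vol+\cE\int v_i^{nn}\Delta\psi_i\,d\vol+O(r^2).
\]
The first integral is $O(q^2)=o(\cE)$. The functions $\rho\Delta\psi_i$ converge to $\Delta\psi$ weakly in the space dual to $L^p$. This gives (1).

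Suppose $\nu''=0$ on $B_\ell(0)$. By positivity, $\nu^{jn}=0$ there, off the hyperplane. Applying $\Delta$ to \eqref{EQ:GAUGE} with $a=n$ gives the linearized Bianchi identity
\[
2\partial_j\nu^{jn}+\partial_n(\nu''-\nu')=0.
\]
So $\partial_n\nu'=0$ off the hyperplane. By \eqref{EQ:NOATOM}, $\nu'$ does not charge the hyperplane. This gives (2).

\emph{Step 4. There is a matrix function $\bar k$ with $\bar k^+=k$ and $\bar k^{jn}$ odd, such that}
\begin{equation}\label{EQ:FIRST}
\|\bar k\|_{C^1}\leq Cq,\qquad\|h-\bar k\|_2=o(q).
\end{equation}
Let $\beta$ denote any tensor with $|\beta|\leq Ce^{C\Phi}\sum|\Hess f_j|$, and let $\gamma=2n/(n+1)<2$. By \eqref{EQ:POSITIVE} and H\"older's inequality, $\|\beta\|_\gamma\leq C\cE^{1/2}$. Testing the harmonicity of $F^a$ with $\zeta h^{jl}$ gives
\[
\partial_ah^{jl}=\beta+\partial E.
\]
The fields $V_j=\nabla f_j$ are bounded and divergence free on $M$. So the definition of the Lie bracket \cite{Gigli} gives, on each sheet,
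\[
\int\big(V_lu\,V_j\zeta-V_ju\,V_l\zeta\big)\,d\vol=-\int\zeta\,\langle[V_j,V_l],\nabla u\rangle\,d\vol.
\]
This identity extends from test functions to $u\in W^{1,2}(M)$ and bounded $\zeta\in W^{1,2}(M)$ with compact support, with no boundary condition. In the chart it reads
\[
\partial_jh^{ln}-\partial_lh^{jn}=\beta+\partial E.
\]
Together with \eqref{EQ:GAUGE} and \eqref{EQ:W}, we obtain the triangular system
\[
\Delta h^\top=\partial\beta+\partial\partial E,\qquad\Delta h^{nn}=\partial\partial h^\top+\partial\partial E,\qquad\Delta h^{jn}=\partial\beta+\partial\partial h^++\partial\partial E.
\]
Interior estimates, applied to these equations in turn, give $h=h^\flat+h^\sharp$ with $\|h^\flat\|_{W^{1,\gamma}}\leq C\cE^{1/2}$ and $\|h^\sharp\|_2=o(q)$. Here we used \eqref{EQ:ERR} and $q\leq\cE^{1/2}$. Let $\eta_t$ be a mollifier of scale $t$. Since $W^{1,\gamma}\subset W^{1/2,2}$,
\[
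\|h-h*\eta_t\|_2\leq Ct^{1/2}\cE^{1/2}+o(q).
\]

Next, \eqref{EQ:GAUGE} gives $\partial_nh^{jn}=-\partial_lm^{jl}+\partial E$, where $m^{jl}$ is a linear function of $h^+$. Since $h^{jn}$ is odd, we can integrate this from $y_n=0$. Let $\bar k^{jn}$ be the contribution of $k$ to the result. Then $\|\bar k\|_{C^1}\leq Cq$, and $h-\bar k$ is a sum of functions of $L^1$ norm $O(\cE)$ and of first derivatives of such functions. So
\[
\|(h-\bar k)*\eta_t\|_2\leq Ct^{-1-n/2}\cE,\qquad\|\bar k-\bar k*\eta_t\|_2\leq Ctq.
\]
Take $t=\cE^{1/(n+3)}$. Both $t^{1/2}\cE^{1/2}$ and $t^{-1-n/2}\cE$ then equal $\cE^{(n+4)/(2n+6)}$, which is $o(q)$ by the choice of $s$. This proves \eqref{EQ:FIRST}. By \eqref{EQ:JN}, the bound on $h-\bar k$ also holds in $L^2(\vol)$.

\emph{Step 5. Proof of (3).} The family $\cZ_i$ has at most $C\eps^{1-n}$ points, and we may assume that they converge. Let $z'$ be one of them and $y_0=F(z')$. The matrix $S=(I+\bar k(y_0))^{-1/2}$ is block diagonal and $|S-I|\leq Cq$. So $\wt F=SF$ is a frame at $(z',\eps r)$, with $\lambda\to1$ and
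\[
\wt h=S(h-\bar k(y_0))S.
\]
By \eqref{EQ:FIRST}, the last two terms of $\cE(\wt F)$ are at most $(C\eps^{3/2}+o(1))\cE$.

Let $D$ be the ball of radius $2L\eps$ about $\lim y_0$. Subtracting from $v$ the Newtonian potential of $\nu^+|_D$ leaves a harmonic function. So there is an even harmonic polynomial $k_1$ with
\[
\fint_D|v-k_1|\leq C\eps^{2-n}(\nu'+\nu'')(D)+\eps^2.
\]
In the first term of $\cE(\wt F)$, use the polynomial
\[
y\mapsto S\big[(k+\cE k_1)(y-Sy_0+y_0)-k(y_0)\big]S.
\]
At $y=\wt F$ the argument $y-Sy_0+y_0$ differs from $F$ by $O(q)$. This causes an error $O(q^2)=o(\cE)$. Hence
\[
\limsup\,\eps^{n-2}\cE(\wt F)/\cE\leq C(\nu'+\nu'')(D)+C\eps^{n-1/2}.
\]
The balls $D$ have bounded overlap, so summing over $z'$ gives (3).
\end{proof}

\subsection{Estimates at one scale}
Let $v_n(t)$ be the volume of a ball of radius $t$ in the $n$-dimensional space form with Ricci curvature $-1$. We call $(z,r)$ \emph{$\kappa$-flat} if
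\[
\vol B_{Lr}(x)\geq(\tfrac12-\kappa)\,v_n(Lr)\quad\text{for all }x\in\partial M\cap B_{2r}(z).
\]
By Bishop--Gromov, $(z',r')$ is then $\kappa$-flat for all $z'\in\partial M\cap\overline B_r(z)$ and $r'\leq r/2$.

\begin{lemma}\label{LEM:ONESTEP}
Let $u$ be Dirichlet harmonic on $B_{Lr}(z)$, let $\psi$ be admissible at $(z,r)$, and put $t=r^{2-n}T(\psi)$. The following hold, with constants independent of $M$, $u$ and $\psi$.
\begin{enumerate}
\item For every $\theta>0$ there is $\delta>0$ such that $t\geq-\theta\Exc(z,r)$ if $(z,r)$ is a $\delta$-ball.
\item There are $\eps\leq1/(2L)$ and $\delta_1,C_1>0$ such that, if $(z,r)$ is a $\delta_1$-flat $\delta_1$-ball and $\cZ$ is an $\eps$-family, then
\[
\sum_{z'\in\cZ}\eps^{n-2}\Exc(z',\eps r)\leq\tfrac18\Exc(z,r)+C_1t^+.
\]
\item There are $m\in\mathbb N$ and $\delta_2,C_2>0$ such that, if $(z,r)$ is a $\delta_2$-ball and $\cZ$ is an $\eps^m$-family of points $z'$ for which $(z',\eps^mr)$ is not $\delta_1$-flat, then
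\[
\sum_{z'\in\cZ}\eps^{m(n-2)}\Lambda(z',\eps^mr)\leq\tfrac18\Lambda(z,r)+C_2t^+.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In each part we argue by contradiction along a blow-up sequence, with $\Lambda>0$ and $\psi_i\to\psi$. If we normalize $\Lambda=1$, then $u_i\to u$ by Lemma \ref{LEM:COMPACT}. Since $\wh M_\infty$ is $\RCD(0,n)$,
\begin{equation}\label{EQ:LIMIT}
t_i\to\frac12\int_{\wh M_\infty}|\nabla u|^2\Delta\psi\geq\int_{\wh M_\infty}\psi\,|\Hess u|^2.
\end{equation}
If $\Exc/\Lambda\to0$, we may instead normalize $\lambda=1$ and apply Lemma \ref{LEM:LINEAR} to frames with $\cE\leq2\Exc$.

(1) This follows from Lemma \ref{LEM:LINEAR}(1) if $\Exc/\Lambda\to0$, and from \eqref{EQ:LIMIT} otherwise.

(2) Choose $\eps$ so small that, when $\nu''(B_\ell(0))=0$, parts (2) and (3) of Lemma \ref{LEM:LINEAR} bound the upper limit there by $1/20$. Suppose that the estimate fails with $\delta_1=1/i$ and $C_1=i$. Its left side is $O(\Exc)$, by Lemma \ref{LEM:LINEAR}(3) if $\Exc/\Lambda\to0$ and trivially otherwise. So $t_i^+=o(\Exc)$.

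If $\Exc/\Lambda\to0$, Lemma \ref{LEM:LINEAR}(1) gives $\nu''(B_\ell(0))=0$, contradicting the choice of $\eps$.

Otherwise normalize $\Lambda=1$, so that $\Exc$ stays bounded away from $0$. By flatness and volume rigidity, $\wh B_{L/2}$ converges to a Euclidean ball, with the boundary converging to $\{y_n=0\}$. By \eqref{EQ:LIMIT} and analyticity, $u=\lambda y_n$. If $\lambda=0$, then $\Lambda(z',\eps r)\to0$ for $z'\in\cZ$. If $\lambda\neq0$, approximate $y_1,\dots,y_{n-1}$ by harmonic functions on $B_{L/4}$ using (C3). By \eqref{EQ:JN}, the resulting frames show that $\Exc(z',\eps r)\to0$. In both cases the left side tends to $0$, a contradiction.

(3) Fix $m$, normalize $\Lambda=1$, and suppose that the estimate fails with $\delta_2=1/i$ and $C_2=i$. Then $t_i^+\to0$. By \eqref{EQ:LIMIT}, $\Hess u=0$ on $\wh B_\ell$. So $|\nabla u|^2$ equals a constant $c\leq C(n)$ there, and $\Lambda(z',\eps^mr)\to c$. This is a contradiction if $c=0$.

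If $c>0$, then by (C4) the ball $\wh B_{10}$ lies in a product $Y\times\R$, with the boundary contained in $Y\times\{0\}$. Each limit of points of $\cZ$ is within $2\eps^m$ of a point $x\in Y\times\{0\}$ with
\[
\vol B_{L\eps^m}(x)\leq(1-2\delta_1)\,\omega_n(L\eps^m)^n.
\]
The same inequality holds along the vertical unit segment through $x$. The $\eps^m$-neighborhoods of these segments have bounded overlap, and each has volume at least $c'\eps^{m(n-1)}$. By \eqref{EQ:ABS}, $\#\cZ\cdot\eps^{m(n-1)}\leq C\eps^{3m/2}$ with $C=C(n,\Theta,\delta_1)$. So the left side is at most $C\eps^{m/2}+o(1)$. This is a contradiction if $m$ was chosen large.
\end{proof}

\subsection{Summation over the scales}\label{SUBSEC:SUM}

\begin{proof}[\bf Proof of Proposition \ref{PRO:BOCHNER}]
Take $\eps,m,\delta_1,\delta_2,C_1,C_2$ from Lemma \ref{LEM:ONESTEP}. We fix $\theta>0$ below in terms of these constants. Then we take $\delta\leq\min\{\delta_0,\delta_1,\delta_2,\Theta/2\}$ as in Lemma \ref{LEM:ONESTEP}(1).

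Choose $\varphi_0\in\cT(M)$ supported in $\Omega$, with $0\leq\varphi_0\leq1$ and $\varphi_0=1$ on $\supp\varphi$. It suffices to treat $(\varphi+\tau)\varphi_0^6=\varphi+\tau\varphi_0^6$ for $\tau>0$, and we rename this function $\varphi$. Suppose that $T(\varphi)<0$.

Let $r_k=\eps^kr_0$, where $r_0$ is so small that every pair $(z,r)$ with $z\in\partial M$ near $\supp\varphi$ and $r\leq r_0$ is a $\delta$-ball. Let $\mathcal N_k$ be a maximal $r_k$-separated subset of $\partial M$. For $z\in\mathcal N_k$ take a cutoff $\xi_z$ as in (C1), equal to $1$ on $B_{\ell r_k}(z)$ and supported in $B_{2\ell r_k}(z)$. Put $\xi=\sum_z\xi_z$ and $\chi_z=\xi_z\,g(\xi)/\xi$, where $g\colon\R\to[0,1]$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$.

The function $1-\sum\chi_z$ is nonnegative and vanishes near $\partial M$. So the numbers $t_z=T(\varphi\chi_z)$ satisfy
\begin{equation}\label{EQ:SUM}
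\sum_{z\in\mathcal N_k}t_z\leq T(\varphi)<0.
\end{equation}
Define
\[
e_k=\sum_{z\in\mathcal N_k}\varphi(z)r_k^{n-2}\Exc(z,r_k),\qquad b_k=\sum_{\substack{z\in\mathcal N_k\\(z,r_k)\text{ not $\delta_1$-flat}}}\varphi(z)r_k^{n-2}\Lambda(z,r_k).
\]
Assign each point of $\mathcal N_{k+1}$ and of $\mathcal N_{k+m}$ to a point of $\mathcal N_k$ within distance $r_k$.

If $\varphi_0(z)\geq\sqrt{r_k}$ and $r_0$ is small, then $\varphi\chi_z/\varphi(z)$ is admissible at $(z,r_k)$, and $\varphi\leq2\varphi(z)$ on $\overline B_{r_k}(z)$. If $\varphi_0(z)<\sqrt{r_k}$, then $\varphi+r_k|\nabla\varphi|+r_k^2|\Delta\varphi|=O(r_k^3)$ on $B_{2\ell r_k}(z)$. Since $w$ is locally integrable, points of the second kind and the points assigned to them contribute $O(r_k)$ to all the sums below.

Lemma \ref{LEM:ONESTEP}(1) and \eqref{EQ:SUM} give
\begin{equation}\label{EQ:PARTS}
\sum t_z^+\leq\sum t_z^-\leq\theta e_k+O(r_k).
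\end{equation}
Apply Lemma \ref{LEM:ONESTEP}(2) at the flat points of $\mathcal N_k$. At the other points use $\Exc\leq\Lambda$ and volume doubling. Apply Lemma \ref{LEM:ONESTEP}(3) as well, recalling that non-flat points can only be assigned to non-flat points. With \eqref{EQ:PARTS} we get
\begin{align*}
e_{k+1}&\leq(\tfrac14+2C_1\theta)\,e_k+C_3b_k+O(r_k),\\
b_{k+m}&\leq\tfrac14b_k+2C_2\theta\,e_k+O(r_k),
\end{align*}
where $C_3=C_3(n,\eps)$. Choose $\theta$ with $8C_1\theta\leq1$ and $8C_2C_3\theta\leq1$. Summing both inequalities over $k\leq k_0$ bounds $\sum_{k\leq k_0}(e_k+b_k)$ independently of $k_0$. So $e_k\to0$. By \eqref{EQ:SUM} and \eqref{EQ:PARTS}, $T(\varphi)\geq-\theta e_k-O(r_k)\to0$, a contradiction.
\end{proof}

\section{Properties of $\ncRCD(K,N)$ spaces with boundary}

\subsection{The doubling theorem}
We first recall why very weak subsolutions are bounded.

\begin{lemma}\label{LEM:MEAN}
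Let $M$ be $\RCD(-1,n)$ and let $0\leq W\in L^1(B_{2r}(x))$. Suppose that $\int W(\Delta\varphi+2\varphi)\geq0$ for all nonnegative $\varphi\in\cT(M)$ supported in $B_{2r}(x)$. Then $W\leq C(n,r)\fint_{B_{2r}(x)}W$ almost everywhere in $B_r(x)$.
\end{lemma}

\begin{proof}
Let $\xi$ be a cutoff equal to $1$ on $B_{3r/2}(x)$, and test with $\xi p_t(y,\cdot)$, where $p_t$ is the heat kernel, $y\in B_r(x)$ and $t\leq1$. The Gaussian bounds for $p_t$ and its gradient \cite{JLZ} give $\partial_tP_t(\xi W)(y)\geq-2P_t(\xi W)(y)-C\fint W$. Integrate from $t$ to $1$ and let $t\to0$.
\end{proof}

Let $\mathcal G\subset(0,1]$ be the union of the intervals $(\Theta-\delta(N,\Theta),1]$ over all $\Theta$ that satisfy $(\mathrm H_\Theta)$.

\begin{proposition}\label{PRO:DOUBLE}
An $\ncRCD(K,N)$ space $X$ with $\vartheta(X)\subset\mathcal G$ doubles.
\end{proposition}

\begin{proof}
We may assume $K\geq-1$. The density attains its minimum on compact sets. So Proposition \ref{PRO:BOCHNER} holds on every open subset of $X\times\R$, and $\sigma(B_r(z))\geq c\,r^{N-1}$ holds locally uniformly on $\partial X$. By Section \ref{SUBSEC:DOUBLE}, it remains to prove \eqref{EQ:BE} on $\wh X$.

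Let $Q_t=e^{-t\sqrt{-\Delta}}$ be the Poisson semigroup of $\wh X$. It is Markov, and by subordination $\Delta Q_t$ is bounded on $L^\infty$ for $t>0$. Let $g\in L^2\cap L^\infty(\wh X)$ and $f=Q_\tau g$ with $\tau>0$.

The function $U(x,t)=(Q_tg)_o(x)$ is bounded and Dirichlet harmonic on $X\times(0,\infty)$. By Proposition \ref{PRO:BOCHNER}, Lemma \ref{LEM:MEAN} and the Caccioppoli inequality, $W=|\nabla U|^2$ is bounded for $t\geq\tau/2$. So $f_o$ is Lipschitz. The same argument, with (C2), applies to $f_e$. Hence $f$ is Lipschitz on $\wh X$.

The map $t\mapsto W(\cdot,t)\in L^1(X)$ is smooth. Testing Proposition \ref{PRO:BOCHNER} with products, we find
\[
\int W(\cdot,\tau)\Delta\phi\geq-\int\phi\,(\partial_t^2W+2W)(\cdot,\tau)\qquad\text{for }0\leq\phi\in\cT(X).
\]
Here $W(\cdot,\tau)=|\nabla f_o|^2+f_1^2$, where $f_1=\partial_tU(\cdot,\tau)$ lies in the domain of the Dirichlet Laplacian. So $\int f_1^2\Delta\phi=2\int\phi(|\nabla f_1|^2+f_1\Delta f_1)$. Adding \eqref{EQ:BE} for $f_e$, we obtain $G\in L^1(X)$ with
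\begin{equation}\label{EQ:EVEN}
\int_X\big(|\nabla f_e|^2+|\nabla f_o|^2\big)\Delta\phi\geq-\int_X\phi\,G\qquad\text{for }0\leq\phi\in\cT(X).
\end{equation}

Next consider the bounded function $a=\langle\nabla f_e,\nabla f_o\rangle$. Blow up at a regular boundary point $z$. The limits of $f_e$ and $f_o$ are Lipschitz harmonic functions on $\R^N_+$, with Neumann and Dirichlet conditions respectively. So they are linear, with orthogonal gradients. By (C3), $\fint_{B_t(z)}|a|\to0$ as $t\to0$. Let $A$ be compact and let $A'$ be its closed $1$-neighborhood. The lower bound on $\sigma$, Fubini's theorem and dominated convergence give
\begin{equation}\label{EQ:CROSS}
\frac1t\int_{A\cap B_{2t}(\partial X)}|a|\leq C\int_{A'}\fint_{B_{4t}(z)}|a|\,d\vol\,d\sigma(z)\longrightarrow0.
\end{equation}

Now let $\varphi\geq0$ be a compactly supported Lipschitz function on $\wh X$ with bounded Laplacian. By (C1), take an even cutoff $\eta_t$ equal to $1$ on $B_t(\partial X)$ and supported in $B_{2t}(\partial X)$. Write
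\[
\varphi=(1-\eta_t)\varphi+\eta_t\varphi_e+\eta_t\varphi_o,
\]
with the last two terms extended evenly and oddly, and pair the Laplacian of each term with
\[
|\nabla f|^2=|\nabla f_e|^2+|\nabla f_o|^2\pm2a.
\]
The first term is supported in the open sheets, so it satisfies \eqref{EQ:BE} by (C2). The second is even and nonnegative, so by \eqref{EQ:EVEN} its contribution has nonnegative lower limit as $t\to0$. The third is odd and pairs only with $a$. Since $|\varphi_o|\leq Ct$ on $B_{2t}(\partial X)$, its Laplacian is $O(1/t)$. So its contribution tends to $0$ by \eqref{EQ:CROSS}. This proves \eqref{EQ:BE} for $f$ and $\varphi$.

Finally, let $0\leq\varphi\in D(\Delta)\cap L^\infty$ have bounded Laplacian. Then $Q_t\varphi$ is nonnegative and Lipschitz, with bounded Laplacian. Multiply it by even cutoffs from (C1) that exhaust $\wh X$, and then let $t\to0$. Since $|\nabla f|^2\in L^1$, inequality \eqref{EQ:BE} passes to the limit. The functions $f=Q_\tau g$ are dense in $\{f\in D(\Delta):\Delta f\in W^{1,2}\}$ for the graph norm, so \eqref{EQ:BE} holds in general.
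\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{THM:DOUBLE}]
We use induction on $N$. First, $\ncRCD(0,N)$ cones double. For $N=2$, a cone with boundary is a sector of angle at most $\pi$, and its double is a cone of angle at most $2\pi$. For $N\geq3$, the boundary of a cone is the cone over the boundary of its cross-section, and its double is the cone over the double of the cross-section. So the claim follows from the induction hypothesis and \cite{Ket}.

Hypothesis $(\mathrm H_1)$ holds by volume rigidity. So $\mathcal G=(\Theta,1]$ for some $\Theta\in[0,1)$. Suppose $\Theta>0$, and let $Y$ be an $\ncRCD(0,N)$ space with asymptotic volume ratio at least $\Theta$. Either some point has density $\Theta$, and then $Y$ is a cone, or $\vartheta(Y)\subset\mathcal G$. In both cases $Y$ doubles. Thus $(\mathrm H_\Theta)$ holds, and so $\Theta\in\mathcal G$, which is absurd. Therefore $\mathcal G=(0,1]$. The theorem follows from Proposition \ref{PRO:DOUBLE} and Lemma \ref{LEM:APRIORI}.
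\end{proof}

Combining Theorem \ref{THM:DOUBLE} with Lemma \ref{LEM:APRIORI} and Theorem \ref{THM:BNS}(4) gives the following.

\begin{corollary}\label{COR:STAB}
In every $\ncRCD(K,N)$ space, $\sigma(B_r(z))\geq c(K,N)\vol(B_r(z))/r$ for $z\in\partial X$ and $r\leq1$. If $X_i\to X$ is a non-collapsed convergent sequence of such spaces, then $\partial X_i\to\partial X$ locally in the Hausdorff sense.
\end{corollary}

\subsection{Local topology in dimension three}
The fixed set of a reflection of a $3$-manifold can be wildly embedded. So Theorem \ref{THM:ORB} does not follow formally from Theorem \ref{THM:DOUBLE}, and we need a second argument on the density.

\begin{proof}[\bf Proof of Theorem \ref{THM:ORB}]
For interior points, apply Theorem \ref{THM:3D}(1) to $\wh X$. Let $z\in\partial X$. By Corollary \ref{COR:STAB}, the cross-section of a tangent cone at $z$ is a positively curved Alexandrov surface with boundary, hence a disc. Its double is a sphere, so $\wh X$ is a manifold near $\partial X$. By Smith theory, the fixed set $\partial X$ of the reflection is a $\Z_2$-homology manifold. It separates locally, so it has dimension two and is a surface \cite[Section V.16]{Bre}.

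Call $z$ \emph{tame} if it has a neighborhood as in the theorem. By Bing's theorem \cite{Bing}, $z$ is tame provided that $X^\circ$ is locally simply connected at all points of $\partial X$ near $z$. Suppose that non-tame points exist, and let $\Theta>0$ be the supremum of their densities over all $\ncRCD$ spaces of dimension three.

\emph{Step 1. If $Y$ is an $\ncRCD(0,3)$ space with boundary and with asymptotic volume ratio at least $\Theta$, then $Y^\circ$ is simply connected.} This is clear if $Y$ is a cone, since its cross-section is a disc. Otherwise all densities exceed $\Theta$, so all boundary points are tame. Then $\partial Y$ is collared and $\pi_1(Y^\circ)=\pi_1(Y)$.

If $\wh Y$ were not a manifold, Theorem \ref{THM:3D}(2) and (4) would exhibit it as a quotient of $\R^3$ by an involution with discrete fixed set. By Smith theory there would be exactly one fixed point. But the non-manifold points of $\wh Y$ come in pairs. So $\wh Y$ is a manifold, homeomorphic to $\R^3$, and its retract $Y$ is simply connected.

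\emph{Step 2.} Define $\delta$-controlled spaces using this $\Theta$. By Theorem \ref{THM:BNS}(1) there is $c\in(0,1)$ such that, for small $\delta$, the unit ball of a $\delta$-controlled space contains a point at distance at least $c$ from the boundary. We claim that there are $\delta,C>0$ with the following property. \emph{Let $(X,x)$ be $\delta$-controlled, and let $\wh X$ be a manifold on $B_{1/\delta}(x)$. Then every geodesic quadrilateral with vertices in $B_{10}(x)\setminus B_c(\partial X)$ is contractible in $X^\circ\cap B_C(x)$.}

Consider a sequence of counterexamples with $\delta\to0$ and $C\to\infty$. If $d(x,\partial X)\to\infty$, we contradict Theorem \ref{THM:3D}(3) after rescaling. Otherwise the spaces and their boundaries converge to a space $Y$ as in Step 1 and its boundary. The quadrilaterals converge to one with vertices in $Y^\circ$. Its sides miss $\partial Y$, since otherwise reflecting part of a side would produce branching geodesics in $\wh Y$, contrary to \cite{Deng}. So it bounds a singular disc in $Y^\circ$. Triangulate this disc finely, lift the vertices to $X$, join them by geodesics, and fill the small triangles by Theorem \ref{THM:3D}(3). This gives the required contraction, and proves the claim.

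\emph{Step 3.} Take a non-tame point $z$ with $\vartheta(z)>\Theta-\delta$. Step 2 applies at all small scales and all points near $z$. Let $\gamma$ be a loop in $X^\circ\cap B_r(z')$, where $z'\in\partial X$ is near $z$ and $r$ is small. Replace $\gamma$ by a homotopic geodesic polygon with vertices $x_a$ and sides shorter than $r_0$, where $r_0<d(\gamma,\partial X)$.

Let $r_j=2^jr_0$, and stop at the first $j_0$ with $r_{j_0}\geq2r$. Put $x_a^0=x_a$. For $0<j<j_0$ choose $x_a^j\in B_{r_j}(x_a)$ at distance at least $cr_j$ from $\partial X$. Let all the $x_a^{j_0}$ be one point of $B_{r_{j_0}/2}(z')$ at distance at least $cr_{j_0}/2$ from $\partial X$. By Step 2, each quadrilateral $x_a^jx_{a+1}^jx_{a+1}^{j+1}x_a^{j+1}$ contracts in $X^\circ$ within distance $Cr_j$ of $x_a$. So $\gamma$ contracts in $X^\circ\cap B_{C'r}(z')$. By Bing's theorem $z$ is tame, a contradiction.
\end{proof}

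\section{$\ncRCD(2,3)$ spaces with boundary}\label{SEC:POS}

We start with a construction used in both classification theorems. Let $X$ be an $\ncRCD(K,3)$ space with $\partial X\neq\emptyset$. Let $Z=\wh X$ if this is an orientable manifold, and otherwise let $Z$ be the branched cover of $\wh X$ from Theorem \ref{THM:3D}(2). The universal cover $\wt Z$ is an $\ncRCD(K,3)$ manifold \cite{MW}.

Isometries lift to both covers. So $X=\wt Z/G$ for a group $G$ of isometries acting properly discontinuously. Nontrivial stabilizers have order two and reverse orientation. They are generated by a reflection at points over $\partial X$, and by an involution with an isolated fixed point at points over the cone points of $X$.

We call the components of the preimage of $\partial X$ \emph{mirrors}. By Theorem \ref{THM:ORB} they are disjoint, locally flat surfaces, and each is fixed pointwise by a reflection. Let $\wt X$ be the closure of a component of the complement of the mirrors, and let $G_0$ be its stabilizer. Then $X=\wt X/G_0$. The group $G_0$ acts freely on $\partial\wt X$, and its nontrivial elements have discrete fixed sets.

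\begin{proposition}\label{PRO:COMPACT}
If $\wt Z$ is compact, then $X$ is homeomorphic to $D^3$ or $D^3/\{\pm1\}$.
\end{proposition}

\begin{proof}
By the Poincar\'e conjecture, $\wt Z$ is homeomorphic to $\s^3$. By Smith theory, the fixed set of each reflection is a $2$-sphere. Being locally flat, it bounds two balls, and the reflection exchanges them. So each mirror bisects the volume of $\wt Z$. Two disjoint spheres cannot both do this. Hence there is one mirror, and $\wt X$ is a ball.

Since $G_0$ acts freely on $\partial\wt X$, it has order at most two. If it has order two, Smith theory shows that it fixes exactly one point. Remove a conical neighborhood of the corresponding point of $X$. What remains is a compact manifold with two boundary copies of $\RP^2$, doubly covered by $\s^2\times[0,1]$. As in \cite{DGGM}, it is $\RP^2\times[0,1]$, by \cite[Theorem 9.6]{Hem} and the Poincar\'e conjecture. Thus $X$ is the closed cone over $\RP^2$.
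\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{THM:POS}]
The space $\wt Z$ is $\RCD(2,3)$, hence compact. Apply Proposition \ref{PRO:COMPACT}.
\end{proof}

\section{$\ncRCD(0,3)$ spaces with boundary}\label{SEC:NONNEG}

\begin{proof}[\bf Proof of Theorem \ref{THM:NONNEG}]
We keep the notation of Section \ref{SEC:POS}. By Proposition \ref{PRO:COMPACT} we may assume that $\wt Z$ is noncompact. If $Z$ is compact, then $\wt Z$ contains a line and splits \cite{GigliS}. Otherwise Theorem \ref{THM:3D}(4) applies. This leaves two cases.

\medskip
\noindent\textbf{Case 1:} \emph{$Z=\wt Z$ is homeomorphic to $\R^3$.} Then $G$ has order two or four. Its orientation preserving elements act freely, while every involution of $\R^3$ has a fixed point. So $G=\Z_2$ and $\wh X=Z$.

By Smith theory, $\partial X$ is a plane. In the one-point compactification $\s^3$ it becomes a sphere that is locally flat except perhaps at one point. By \cite{HM}, the closure of at least one of its complementary domains is a $3$-cell. Hence $X$ is a closed ball with a boundary point removed, that is, $\R^3_+$.

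\medskip
\noindent\textbf{Case 2:} \emph{$\wt Z$ is isometric to $\Sigma\times\R$.} Here $\Sigma$ is a nonnegatively curved Alexandrov sphere or plane. If $\Sigma$ is flat, the mirrors are parallel planes, and we take the factor $\R$ orthogonal to them. If $\Sigma$ is not flat, it contains no line. In both situations $G$ preserves the splitting. A reflection then acts trivially on one of the factors. Since mirrors are disjoint, either all of them are slices $\Sigma\times\{t\}$, or all are products of a curve with $\R$.

Suppose that the mirrors are slices. Then $\wt X=\Sigma\times I$, where $I=[0,\infty)$ or $I=[-a,a]$. The subgroup of $G_0$ acting trivially on $I$ has index at most two. It acts freely on $\Sigma$, because fixed sets are discrete. Taking $S$ to be the quotient of $\Sigma$ by this subgroup, we obtain (2).

Suppose now that the mirrors are products of curves with $\R$, so that $\Sigma$ is not flat. Its curvature measure is finite, nonzero and invariant under isometries. So some compact subset of $\Sigma$ meets all of its translates. Since $G$ acts properly, the homomorphism $G\to\mathrm{Isom}(\R)$ has finite kernel and discrete image.

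Two disjoint mirrors would generate an infinite dihedral subgroup of this kernel. So there is one mirror, and $\wt X=D\times\R$ with $D$ a disc or a half-plane. The kernel of $G_0\to\mathrm{Isom}(\R)$ is a finite group acting freely on $D$, so it is trivial. Hence $G_0$ is $1$, $\Z_2$, $\Z$ or $\Z_2*\Z_2$.

If $G_0$ is trivial or $\Z$, then $X$ is $D\times\R$ or a $D$-bundle over the circle. For a disc this gives $D^2\times\R$, the solid torus and the solid Klein bottle. For a half-plane it gives the three spaces $S\times[0,\infty)$ in (3).

Otherwise, each element of $G_0$ that reverses $\R$ acts on $D$ as an involution without fixed points on $\partial D$. So $D$ is a disc, and the involution is conjugate to $-\mathrm{id}$. If $G_0=\Z_2$, we get $(D^2\times\R)/\{\pm1\}$. If $G_0=\Z_2*\Z_2$, then $X$ consists of two copies of $(D^2\times[-1,1])/\{\pm1\}$ glued along $D^2\times\{1\}$. Every homeomorphism of $D^2$ is isotopic to a linear one, which extends over either copy. So the result does not depend on the gluing map, and it is $(D^2\times\s^1)/\big((x,\zeta)\sim(-x,\bar\zeta)\big)$.
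\end{proof}

\end{document}
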